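\documentclass{amsart}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Fun}{\mathrm{Fun}}
\newcommand{\tr}{\mathrm{tr}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{On the exponent in the nilpotence conjecture of J.P.~May}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
May's conjecture, proved by Mathew, Naumann, and Noel, says that the Hurewicz kernel of an $H_\infty$-ring spectrum consists of nilpotent elements. We bound the order of nilpotence. For connective rings the optimal exponent in degree $n$ is at most $(n+1)^{n+38}$. It is at least $2^{n/2}$ for even $n$, but is bounded by a polynomial for odd $n$. The proof combines power operations with iterated Tate constructions and does not use the nilpotence theorem of Devinatz, Hopkins, and Smith, which we recover as a corollary.
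\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Nishida \cite{Nis73} proved the nilpotence of the positive stable stems by applying extended powers to a relation $p^ax=0$. His argument is elementary and says which power of $x$ vanishes. May conjectured that the same phenomenon occurs wherever extended powers are available: in an $H_\infty$-ring spectrum, every class with trivial integral Hurewicz image should be nilpotent \cite[Ch.~II, Conj.~2.7]{BMMS86}. Nishida's method settled this for classes of order $p$ \cite[Ch.~II, Thm.~6.2]{BMMS86}. The general case was proved by Mathew, Naumann, and Noel \cite{MNN15}. They bound the order of nilpotence in each Morava $K$-theory and then invoke the nilpotence theorem \cite{DHS88,HS98}, at which point the bound is lost.

Two questions remain. How large is the exponent? And can the conjecture be proved from the $H_\infty$-structure, as Nishida's theorem was, without the nilpotence theorem? In this paper we answer the second question affirmatively, and the first up to a logarithmic factor in the exponent.

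\begin{thmA}\label{thm:A}
For $n\geq 1$, let $\nu(n)$ be the least $N$ such that $x^N=0$ for every connective $H_\infty$-ring spectrum $R$ and every $x$ in the kernel of $\pi_nR\to H_n(R;\bZ)$. Then
\begin{align*}
2^{n/2}\leq \nu(n)&\leq (n+1)^{n+38} &&\text{if $n$ is even,}\\
\nu(n)&\leq 2(4n+2)^{16} &&\text{if $n$ is odd.}
\end{align*}
The lower bound already holds for $E_\infty$-ring spectra.
\end{thmA}

That $\nu(n)$ is finite follows from \cite{MNN15} by the infinite product argument of \cite[\S 1]{Mat16}, which yields no estimate. We are not aware of a published estimate. The upper bounds come from the following more precise result, which shows that the exponent grows polynomially with the degree once the additive order is fixed.

\begin{thmA}\label{thm:B}
Let $R$ be a connective $H_\infty$-ring spectrum, $p$ a prime, and $n\geq1$. If $x\in\pi_nR$ satisfies $p^ax=0$ and maps to zero in $H_n(R;\bF_p)$, then
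\[x^N=0\qquad\text{for}\qquad N=\bigl(p(n+1)\bigr)^{a+15}.\]
\end{thmA}

Without the estimates, the argument is short. Let $B$ be an $E_\infty$-ring in which $p$ is nilpotent. If $B^{tC_p}=0$, then $B$ has a power operation which lowers $p$-adic valuations, so $B=0$. If $B\wedge X=0$ for a finite $C_p$-complex $X$, then $B^{tC_p}\wedge X^{C_p}=0$, and $B^{tC_p}$ is again an $E_\infty$-ring in which $p$ is nilpotent. By induction, $B=0$ as soon as $B$ annihilates a finite $(\bZ/p)^m$-complex whose fixed points split off a sphere. A construction of J.~Smith provides such complexes with Adams vanishing lines of arbitrarily small slope, and $B=R[x^{-1}]$ annihilates one of them.

The ingredients have a history. The descent on the order of $p$-torsion is that of \cite{Nis73} and \cite[Thm.~2.1]{MNN15}. That Tate vanishing produces a suitable operation is due to Carmeli, Schlank, and Yanovski \cite[\S4]{CSY22}. Hahn \cite{Hah16} and Clausen, Mathew, Naumann, and Noel \cite{CMNN24} use power operations and Tate constructions to pass between adjacent chromatic heights. Kuhn and Lloyd \cite{KL20} applied Smith's construction to equivariant lens spaces, and our complexes are of their kind. What we add is the induction just described and a filtered form of it in which the powers of $x$ can be counted.

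The paper is organized as follows. In Section~\ref{sec:B} we reduce Theorem~\ref{thm:B} to a vanishing theorem for filtered $E_\infty$-rings (Theorem~\ref{thm:filtered}), which is proved in Section~\ref{sec:power}. In Section~\ref{sec:A} we construct the examples and deduce Theorem~\ref{thm:A}. Section~\ref{sec:apps} discusses what remains open and contains two applications:
\begin{enumerate}
\item May's conjecture implies the nilpotence theorem (Theorem~\ref{thm:DHS}). This reverses the direction of \cite{MNN15} and gives a proof of that theorem by power operations.
\item Explicit powers of a manifold which bound (Proposition~\ref{prop:bordism}).
\end{enumerate}
The finite complexes that we need are constructed in Appendix~\ref{sec:smith}.

\section{The proof of Theorem~\ref{thm:B}}\label{sec:B}

Fix a prime $p$. Cohomology has coefficients in $\bF_p$, and $D_eZ=(Z^{\wedge e})_{h\Sigma_e}$ is the $e$th extended power. For $z\in\pi_nZ$ we write $z^e\in\pi_{ne}D_eZ$ for the image of $z^{\wedge e}$. A map from $Z$ to an $H_\infty$-ring spectrum $R$ taking $z$ to $x$ induces a map $D_eZ\to R$ taking $z^e$ to $x^e$. So Theorem~\ref{thm:B} follows from the case $Z=R$, $w=n$ of the next statement.

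\begin{thm}\label{thm:extended}
Let $n\in\bZ$ and $w\geq1$, and let $Z$ be an $(n-w)$-connective spectrum. If $z\in\pi_nZ$ satisfies $p^az=0$ and maps to zero in $H_n(Z;\bF_p)$, then $z^N=0$ for all $N\geq(p(w+1))^{a+15}$.
\end{thm}

We first assemble three inputs. Let $\varepsilon\in\bZ_{(p)}[\Sigma_r]=\pi_0S_{(p)}[\Sigma_r]$ be an idempotent. It splits a summand off the free right $S_{(p)}[\Sigma_r]$-module of rank one. Tensoring with this summand assigns to each $\Sigma_r$-space $K$ a natural retract $X(K)$ of $(\Sigma^\infty K_+)_{(p)}$. In particular, an action of a group $A$ on $K$ commuting with $\Sigma_r$ makes $X(K)$ an object of $\Fun(BA,\Sp)$.

Let $\cA$ be the Steenrod algebra. As usual, $\cA(m-1)$ is the sub-Hopf algebra generated by $\beta$ and the $P^{p^i}$ with $i\leq m-2$ if $p$ is odd, and by the $Sq^{2^i}$ with $i\leq m-1$ if $p=2$. It agrees with $\cA$ in degrees less than $p^m$. The following lemma is proved in Appendix~\ref{sec:smith}.

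\begin{lemma}\label{lem:smith}
Let $m\geq1$, $q=p^m$, and $A=(\bZ/p)^m$. There are an idempotent $\varepsilon\in\bZ_{(p)}[\Sigma_r]$ and a finite $(A\times\Sigma_r)$-CW complex $K$ of dimension $k<6q^4$ such that:
\begin{enumerate}
\item $H^*X(K)$ is free over $\cA(m-1)$.
\item $X(K^A)$ has a $p$-local sphere as a retract.
\end{enumerate}
\end{lemma}

Freeness gives a vanishing line in the usual way. We include the argument because we need the intercept.

\begin{lemma}\label{lem:line}
Let $\Gamma\subseteq H$ be connected graded Hopf algebras over $\bF_p$ which agree in degrees less than $d$. If an $H$-module $M$ vanishes in degrees less than $c$ and is free over $\Gamma$, then $\Ext_H^{s,t}(M,\bF_p)=0$ for $t<c+sd$.
\end{lemma}

\begin{proof}
The case $s=0$ is clear. The module $H\otimes_\Gamma M$ is free over $H$, hence over $\Gamma$, and its surjection onto $M$ splits over $\Gamma$. So the kernel is free over $\Gamma$, and it vanishes in degrees less than $c+d$. Now use induction on $s$.
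\end{proof}

A \emph{filtered spectrum} is a functor $F\colon(\bZ,\leq)\to\Sp$ of $\infty$-categories. We write $t\colon F_f\to F_{f+1}$ for its transition maps. A \emph{filtered $E_\infty$-ring} is a commutative algebra for the Day convolution product, that is, a lax symmetric monoidal functor $(\bZ,\leq,+)\to\Sp$. Its unit gives a class $1\in\pi_0F_f$ for each $f\geq0$. If $s\geq1$, then $f\mapsto F_{sf}$ is again a filtered $E_\infty$-ring. The following theorem is proved in Section~\ref{sec:power}.

\begin{thm}\label{thm:filtered}
Let $m$, $q$, $k$, and $X=X(K)$ be as in Lemma~\ref{lem:smith}. Suppose that $F$ is a $p$-local filtered $E_\infty$-ring such that:
\begin{enumerate}
\item $p^a\cdot1=0$ in $\pi_0F_1$.
\item Each map $t\colon X\wedge F_f\to X\wedge F_{f+1}$ is zero on homotopy groups.
\end{enumerate}
Then $1=0$ in $\pi_0F_T$ for $T=(2k+1)(m+1)q^a$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:extended}]
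The spectrum $Z$ is a filtered colimit of finite $(n-w)$-connective spectra, and both hypotheses on $z$ hold at some finite stage. Since the powers of $z$ are $p$-primary torsion, we may therefore assume that $Z$ is a finite $p$-local spectrum, and we work $p$-locally from now on. If $p$ and $n$ are both odd, then $z^2=0$. So we assume that $p=2$ or that $n$ is even. Let $q=p^m$ be the least power of $p$ with $q\geq w+2$, and take $X$ and $k$ from Lemma~\ref{lem:smith}.

\emph{Step 1: a filtered ring.} We work with filtered spectra carrying an additional grading by a weight $e\in\bZ$. Place $Z$ in weight one and filter it by $0$ for $f<0$, by $S^n$ for $f=0$, and by $Z$ for $f\geq1$, using the map $z$. The free commutative algebra $P$ on this object is, in weight $e$, a filtration
\[D_eS^n=D_e^0\to D_e^1\to\dots\to D_e^e=D_eZ\]
which is constant from stage $e$ on. Passage to the associated graded is symmetric monoidal and preserves colimits. So, if $Q$ is the cofiber of $z$, then
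\begin{equation}\label{eq:gr}
D_e^j/D_e^{j-1}\simeq D_{e-j}S^n\wedge D_jQ\qquad(0\leq j\leq e).
\end{equation}
The class $z$ lies in weight one and filtration zero. The weight zero part of the commutative algebra $P[z^{-1}]$ is a filtered $E_\infty$-ring $F$ with
\[F_f=\colim_e\Sigma^{-ne}D_e^f,\]
where the colimit is formed along multiplication by $z$. The unit is represented by $z^e$. In particular, the unit map $S^0\to F_s$ factors as
\begin{equation}\label{eq:unit}
S^0\xrightarrow{z^{\wedge s}}\Sigma^{-ns}Z^{\wedge s}\to\Sigma^{-ns}D_s^s\to F_s.
\end{equation}

\emph{Step 2: its unit dies.} By \eqref{eq:unit} with $s=1$, we have $p^a\cdot1=0$ in $\pi_0F_1$. Now take $s=k+1$. The map $X\wedge z^{\wedge s}$ is adjoint to a class in $\pi_{ns}(DX\wedge X\wedge Z^{\wedge s})$ of Adams filtration at least $s$, where $DX$ is the dual of $X$. This finite $p$-local spectrum is $(s(n-w)-k)$-connective, and its cohomology is free over $\cA(m-1)$. By Lemma~\ref{lem:line}, a nonzero class of filtration at least $s$ has degree at least
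\[s(n-w)-k+s(q-1)\geq ns+s-k>ns.\]
So $X\wedge z^{\wedge s}$ is null. By \eqref{eq:unit}, so is $X\to X\wedge F_s$. Using the multiplication of $F$, we see that $t^s\colon X\wedge F_f\to X\wedge F_{f+s}$ is null for all $f$. Theorem~\ref{thm:filtered}, applied to $f\mapsto F_{sf}$, now shows that
\[1=0\in\pi_0F_T\qquad\text{for}\qquad T=(k+1)(2k+1)(m+1)q^a.\]

\emph{Step 3: clearing denominators.} The map
\[z\colon\Sigma^{-ni}D_iS^n\to\Sigma^{-n(i+1)}D_{i+1}S^n\]
is the map of Thom spectra over $B\Sigma_i\to B\Sigma_{i+1}$ for a virtual bundle of rank zero. This bundle is $\bF_p$-oriented by our assumption on $p$ and $n$. By Nakaoka's theorem \cite{Nak60}, the map $H_*(\Sigma_i;\bF_p)\to H_*(\Sigma_{i+1};\bF_p)$ is an isomorphism in degrees at most $i/2$. Hence the cofiber of $z$ has no homotopy in these degrees.

The spectrum $\Sigma^{-nj}D_jQ$ is $(-wj)$-connective. So \eqref{eq:gr} shows that, for $e\geq T$, the cofiber of $\Sigma^{-ne}D_e^T\to\Sigma^{-n(e+1)}D_{e+1}^T$ has no homotopy in degrees at most $(e-T)/2-wT$. It follows that $\pi_{ne}D_e^T\to\pi_0F_T$ is injective for $e\geq(2w+1)T+2$. For these $e$, the class $z^e$ vanishes in $\pi_{ne}D_e^T$, and therefore in $\pi_{ne}D_eZ$.

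Finally, $k<6q^4$ and $m+1\leq q$ give $T\leq72q^{a+9}$. Since $3\leq w+2\leq q\leq p(w+1)$, we obtain
\[(2w+1)T+2\leq2qT\leq144q^{a+10}\leq q^{a+15}\leq(p(w+1))^{a+15}.\qedhere\]
\end{proof}

\section{Power operations in filtered ring spectra}\label{sec:power}

In this section all spectra are $p$-local and $C$ is a cyclic group of order $p$. Actions are trivial unless one has been specified. The Tate construction $M^{tC}$ is the cofiber of the norm map $M_{hC}\to M^{hC}$. It is exact, vanishes on induced objects, and is lax symmetric monoidal, compatibly with the map from $M^{hC}$ \cite[\S I.3]{NS18}. So if $F$ is a filtered $E_\infty$-ring, then so is $f\mapsto F_f^{tC}$, and the natural maps $F_f\to F_f^{tC}$ preserve $1$.

\subsection{Lowering the order of the unit}

The next lemma takes the place of the operation $\theta$ in \cite[Lem.~2.2]{MNN15}.

\begin{lemma}\label{lem:theta}
Let $F$ be a filtered $E_\infty$-ring, and let $f,\ell\geq0$ and $b\geq1$. If $1=0$ in $\pi_0F_\ell^{tC}$ and $p^b\cdot1=0$ in $\pi_0F_f$, then $p^{b-1}\cdot1=0$ in $\pi_0F_{pf+\ell}$.
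\end{lemma}

\begin{proof}
Let $u_i\colon S^0\to F_i$ be the unit. Let $\tr\colon\Sigma^\infty BC_+\to S^0$ be the transfer, and let $c\colon\Sigma^\infty BC_+\to S^0$ be the collapse map.

The $p$th smash power of $p^b\colon S^0\to S^0$ is a $C$-equivariant self-map of $S^0$, that is, a map $\Sigma^\infty BC_+\to S^0$. It is the class of the $C$-set $\{1,\dots,p^b\}^p$. This set has $p^b$ fixed points and $(p^{bp}-p^b)/p$ free orbits, so
\[(p^b)^{\wedge p}=p^bc+p^{b-1}(p^{b(p-1)}-1)\,\tr.\]
Since $p^bu_f$ is null, its $p$th smash power is equivariantly null. Composing with the equivariant multiplication $F_f^{\wedge p}\to F_{pf}$ gives $u_{pf}\circ(p^b)^{\wedge p}=0$. Now $p^bu_{pf}=0$, and $p^{b(p-1)}-1$ is a $p$-local unit. Therefore
\begin{equation}\label{eq:transfer}
p^{b-1}u_{pf}\circ\tr=0.
\end{equation}

By hypothesis, $1\in\pi_0F_\ell^{hC}$ is the norm of a class $\alpha\in\pi_0(F_\ell\wedge BC_+)$. The composite $(F_\ell)_{hC}\to F_\ell^{hC}\to F_\ell$ is $F_\ell\wedge\tr$, so this map takes $\alpha$ to $1$. Thus the composite
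\[S^0\xrightarrow{\alpha}F_\ell\wedge BC_+\xrightarrow{F_\ell\wedge\tr}F_\ell\xrightarrow{F_\ell\wedge p^{b-1}u_{pf}}F_\ell\wedge F_{pf}\to F_{pf+\ell}\]
represents $p^{b-1}\cdot1$. It is null by \eqref{eq:transfer}.
\end{proof}

\subsection{Induction on the rank}

We can now prove Theorem~\ref{thm:filtered} when the transition map is equivariantly null.

\begin{prop}\label{prop:induction}
Let $A=(\bZ/p)^m$ with $m\geq0$. Let $\varepsilon\in\bZ_{(p)}[\Sigma_r]$ be an idempotent, and let $K$ be a finite $(A\times\Sigma_r)$-CW complex such that $X(K^A)$ has a sphere as a retract. Suppose that $F$ is a filtered $E_\infty$-ring such that:
\begin{enumerate}
\item $p^a\cdot1=0$ in $\pi_0F_1$.
\item The map $t\colon X(K)\wedge F_0\to X(K)\wedge F_1$ is null in $\Fun(BA,\Sp)$.
\end{enumerate}
Then $1=0$ in $\pi_0F_T$ for $T=(m+1)p^{am}$.
\end{prop}

\begin{proof}
If $m=0$, then a suspension of $F_0\to F_1$ is a retract of a null map, and the claim follows.

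Let $m\geq1$ and write $A=C\times A'$. The Tate construction is an exact functor $\Fun(BA,\Sp)\to\Fun(BA',\Sp)$. For every spectrum $M$ there are natural $A'$-equivariant maps
\[X(K^C)\wedge M^{tC}\to(X(K^C)\wedge M)^{tC}\to(X(K)\wedge M)^{tC}.\]
The first is an equivalence because $X(K^C)$ is finite and has trivial $C$-action. The second is an equivalence because $K$ is obtained from $K^C$ by attaching finitely many free $C$-cells.

Applying $(-)^{tC}$ to hypothesis (2), we find that $X(K^C)\wedge F_0^{tC}\to X(K^C)\wedge F_1^{tC}$ is null in $\Fun(BA',\Sp)$. Also $p^a\cdot1=0$ in $\pi_0F_1^{tC}$, and $(K^C)^{A'}=K^A$. So the inductive hypothesis applies to $A'$, $K^C$, and $F^{tC}$. It gives
\[1=0\in\pi_0F_\ell^{tC}\qquad\text{for}\qquad\ell=mp^{a(m-1)}.\]

Put $f_0=1$ and $f_{i+1}=pf_i+\ell$. By Lemma~\ref{lem:theta}, we have $p^{a-i}\cdot1=0$ in $\pi_0F_{f_i}$ for $0\leq i\leq a$. This finishes the proof, since
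\[f_a=p^a+\ell\,\frac{p^a-1}{p-1}\leq p^a+mp^{am}\leq(m+1)p^{am}.\qedhere\]
\end{proof}

\subsection{Making the nullhomotopy equivariant}

An equivariant map which is zero on homotopy groups need not be equivariantly null, and the same is true of a long composite of such maps. We get around this by shearing the filtration along the Whitehead tower, in the spirit of Deligne's d\'ecalage. This leaves $\pi_0$ unchanged.

For a filtered spectrum $F$, let $WF\colon\bZ^{\mathrm{op}}\times\bZ\to\Sp$ be given by $(WF)_{j,f}=\tau_{\geq j}F_f$. Let $\phi\colon\bZ^{\mathrm{op}}\times\bZ\to\bZ$ be the order-preserving homomorphism $\phi(j,f)=f-2j$, and write $\phi_!$ for left Kan extension along it. Define
\[GF=\phi_!WF,\qquad\text{so that}\qquad(GF)_e=\colim_{f-2j\leq e}\tau_{\geq j}F_f.\]
The functor $W$ is lax symmetric monoidal, and $\phi_!$ is symmetric monoidal for Day convolution. So $G$ preserves filtered $E_\infty$-rings.

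\begin{lemma}\label{lem:shear}
The canonical map $\tau_{\geq i}F_{e+2i}\to(GF)_e$ induces an isomorphism $\pi_iF_{e+2i}\cong\pi_i(GF)_e$. These isomorphisms commute with $t$, and they preserve $1$ if $F$ is a filtered $E_\infty$-ring.
\end{lemma}

\begin{proof}
The pairs $(j,e+2j)$ and $(j+1,e+2j)$, for $j\in\bZ$, form a zigzag in the indexing poset. The part of the zigzag lying above any given element is a nonempty segment, so the zigzag is cofinal. Hence $(GF)_e$ is the cofiber of the difference of the two evident maps
\[\bigvee_j\tau_{\geq j+1}F_{e+2j}\rightrightarrows\bigvee_j\tau_{\geq j}F_{e+2j}.\]
On $\pi_i$ this difference is the map
\[1-t^2\colon\bigoplus_{j<i}\pi_iF_{e+2j}\to\bigoplus_{j\leq i}\pi_iF_{e+2j}.\]
It is injective, and the summand $j=i$ maps isomorphically to its cokernel. The remaining claims follow from naturality.
\end{proof}

\begin{prop}\label{prop:equivariant}
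Let $A$ be a group, and let $X\in\Fun(BA,\Sp)$ have as underlying spectrum a retract of a finite complex with cells in dimensions $0$ through $k$. Let $F$ be a filtered spectrum such that every $t\colon X\wedge F_f\to X\wedge F_{f+1}$ is zero on homotopy groups. Then for every $e$ the map
\[t^{2k+1}\colon X\wedge(GF)_e\to X\wedge(GF)_{e+2k+1}\]
is null in $\Fun(BA,\Sp)$.
\end{prop}

\begin{proof}
We work in $\Fun(\bZ^{\mathrm{op}}\times\bZ\times BA,\Sp)$. This category has a t-structure in which $M$ is connective if each $M_{j,f}$ is $j$-connective. Its truncations are computed pointwise. Put $M\langle u,v\rangle_{j,f}=M_{j+u,f+v}$. This is the Day convolution of $M$ with a representable object. Since $\phi_!$ is symmetric monoidal, we have $(\phi_!M\langle u,v\rangle)_e=(\phi_!M)_{e+v-2u}$, and for $u\leq0\leq v$ the functor $\phi_!$ takes the transition map $M\to M\langle u,v\rangle$ to $t^{v-2u}$.

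Let $M=W(X\wedge F)$. We first show that $t$ is equivariantly null on $\phi_!M=G(X\wedge F)$. The cofiber of $M\langle1,1\rangle\to M\langle0,1\rangle$ lies in the heart, and its value at $(j,f)$ is $\Sigma^jH\pi_j(X\wedge F_{f+1})$. A map from the connective object $M$ to this cofiber is determined by its effect on the groups $\pi_jM_{j,f}$. So our hypothesis implies that the transition map $M\to M\langle0,1\rangle$ lifts to $M\langle1,1\rangle$.

Applying $\phi_!$ to a lift gives equivariant maps $g\colon(\phi_!M)_e\to(\phi_!M)_{e-1}$ with $t\simeq t^2g$. In other words,
\[t\circ(1-tg)\simeq0\qquad\text{in }\Fun(BA,\Sp).\]
By Lemma~\ref{lem:shear}, $t$ is zero on the homotopy groups of $\phi_!M$. So $1-tg$ is an equivalence, and $t$ is equivariantly null.

It remains to compare $M$ with $X\wedge WF$. Regard $X\wedge F$ as constant in $j$, so that $M$ is its connective cover. The object $X\wedge WF$ is connective. The cofiber of $X\wedge WF\langle-k,0\rangle\to X\wedge F$ has value $X\wedge\tau_{<j-k}F_f$ at $(j,f)$, and this has homotopy only in degrees less than $j$. So there are essentially unique maps
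\[X\wedge WF\to M\to X\wedge WF\langle-k,0\rangle\]
over $X\wedge F$. By the same uniqueness, their composite is the transition map. Since $\phi_!$ commutes with $X\wedge-$, it follows that $t^{2k+1}$ factors equivariantly as
\[X\wedge(GF)_e\to(\phi_!M)_e\xrightarrow{t}(\phi_!M)_{e+1}\to X\wedge(GF)_{e+2k+1}.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:filtered}]
Consider the filtered $E_\infty$-ring $F'_f=(GF)_{(2k+1)f}$. By Lemma~\ref{lem:shear}, $\pi_0F'_f\cong\pi_0F_{(2k+1)f}$, compatibly with units. So $F'$ satisfies the first hypothesis of Proposition~\ref{prop:induction}. It satisfies the second by Proposition~\ref{prop:equivariant}. Hence $1=0$ in $\pi_0F'_{(m+1)q^a}\cong\pi_0F_T$.
\end{proof}

\section{The proof of Theorem~\ref{thm:A}}\label{sec:A}

The lower bound comes from the Kahn--Priddy map and is detected in $K$-theory. Its algebraic antecedent is a theorem of Clauwens \cite{Cla10}: the optimal exponent of nilpotence for $p^a$-torsion in a $\lambda$-ring is $p^a+p^{a-1}$.

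Fix $a\geq1$. Let $\lambda\colon\Sigma^\infty\mathbb{RP}^{2a}\to S^0$ be the reduced transfer of the double cover, and let
\[Z=\Sigma^{2a}D(\Sigma^\infty\mathbb{RP}^{2a}).\]
Then $\lambda$ is adjoint to a class $z\in\pi_{2a}Z$. The cells of $Z$ lie in dimensions $0$ through $2a-1$. So $Z$ is connective, and $z$ has trivial integral Hurewicz image.

\begin{prop}\label{prop:lower}
In the free $E_\infty$-ring $\bP Z=\bigvee_eD_eZ$, we have $z^N\neq0$ for all $N<2^a$.
\end{prop}

\begin{proof}
Let $E$ be $2$-complete complex $K$-theory, and let $\xi$ be the complexified tautological line bundle on $\mathbb{RP}^{2a}$. The group $\widetilde E^0(\mathbb{RP}^{2a})$ is cyclic of order $2^a$ with generator $\xi-1$, and $\widetilde E^1(\mathbb{RP}^{2a})=0$ \cite[Prop.~2.7.7]{Ati67}. The transfer of the trivial line bundle is $1+\xi$, so $\lambda^*(1)=\xi-1$. Thus there is an equivalence of $E$-modules $E\wedge Z\simeq E/2^a$ under which $z$ corresponds to a power of the Bott class times the bottom class $y\in\pi_0E/2^a$. It suffices to show that $y^N\neq0$ in the free $K(1)$-local commutative $E$-algebra on $E/2^a$.

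We grade free algebras by weight and localize one weight at a time. The algebra in question is the pushout
\[E\{y\}\wedge_{E\{v\}}E,\qquad v\mapsto2^ay,\quad v\mapsto0,\]
where $E\{v\}$ and $E\{y\}$ are free on classes of degree zero and weight one. By McClure's theorem \cite[Ch.~IX]{BMMS86},
\[\pi_*E\{v\}=E_*[v,\theta v,\theta^2v,\dots].\]
Here $\theta^iv$ has weight $2^i$, and $\psi(c)=c^2+2\theta(c)$ is a ring endomorphism of $\pi_0$. Therefore, as a graded $E\{v\}$-module, $E$ is the Koszul complex on the classes $\theta^iv$. The pushout is then the Koszul complex of $E\{y\}$ on the classes $f_i=\theta^i(2^ay)$. In weights less than $2^a$ it agrees with
\[M=E\{y\}/(f_0,\dots,f_{a-1}).\]

For $b\geq1$, the class $\theta(2^bc)=2^{b-1}\psi(c)-2^{2b-1}c^2$ is divisible by $2^{b-1}$. Hence $f_0,\dots,f_{a-1}$ are all divisible by $2$. Multiplication by $2$ is null on the $E$-module $E/2$, because $\pi_1E/2=0$. So each of these $f_i$ acts by a null map on the $E\{y\}$-module $E\{y\}/2$, and $E\{y\}/2\to M/2$ is split injective. As $y^N$ is nonzero in $\pi_0E\{y\}/2$, it is nonzero in $\pi_0M$.
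\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Proposition~\ref{prop:lower} gives $\nu(2a)\geq2^a$.

Let $R$ be connective and let $x\in\pi_nR$ be in the Hurewicz kernel. Then $x$ lifts to $\pi_n(R\wedge\tau_{\geq1}S^0)$. So $x$ is a sum of $p$-primary torsion classes $x_p$ in the Hurewicz kernel, taken over the primes with $2p-3\leq n$. These primes satisfy $p\leq n+1$.

By \cite[\S1]{Mat16}, the $p$-primary part of the degree $n$ Hurewicz kernel of a connective spectrum is killed by $p^a$, where $a=\lceil n/2\rceil+3$ if $p=2$ and $a=\lceil(n+3)/(2p-2)\rceil+1$ if $p$ is odd. The proof there uses only the classical Adams vanishing line. In both cases $a\leq n/2+4$. By Theorem~\ref{thm:B}, we therefore have $x_p^N=0$ for
\[N=\bigl((n+1)^2\bigr)^{n/2+19}=(n+1)^{n+38}.\]
Components at different primes multiply to zero, so $x^N=0$.

If $n$ is odd, then $2x^2=0$ by graded commutativity. Theorem~\ref{thm:B} applies to $x^2\in\pi_{2n}R$ with $p=2$ and $a=1$, and gives the last bound.
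\end{proof}

\section{Applications}\label{sec:apps}

\subsection{The nilpotence theorem}

The two statements of this subsection are known. The point is that nothing above depends on them, so that we obtain new proofs.

\begin{cor}[Mathew--Naumann--Noel]\label{cor:may}
If $R$ is any $H_\infty$-ring spectrum, then every element of the kernel of $\pi_nR\to H_n(R;\bZ)$ is nilpotent.
\end{cor}

\begin{proof}
Such an element is the image of a class $z$ in the Hurewicz kernel of a finite spectrum mapping to $R$. The class $z$ is torsion. Apply Theorem~\ref{thm:extended} to its primary components.
\end{proof}

Let $I=(p,v_1,v_2,\dots)\subset BP_*$. Let $\cP$ be the Hopf algebra dual to $\cP_*=BP_*BP/I=\bF_p[t_1,t_2,\dots]$. It is the algebra of reduced powers if $p$ is odd, and the double of $\cA$ if $p=2$. For $m\geq2$, let $\cP(m-2)$ be the sub-Hopf algebra generated by the $P^{p^i}$ with $i\leq m-2$, where $P^j=Sq^{2j}$ if $p=2$. It agrees with $\cP$ in degrees less than $p^m$. The following variant of Lemma~\ref{lem:smith} is also proved in Appendix~\ref{sec:smith}.

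\begin{lemma}\label{lem:even}
For each $m\geq2$ there is a nonzero finite $p$-local spectrum $Y$ with only even cells such that $H^*Y$ is free over $\cP(m-2)$.
\end{lemma}

\begin{thm}[Devinatz--Hopkins--Smith]\label{thm:DHS}
If $R$ is any ring spectrum, then every element of the kernel of $\pi_nR\to MU_nR$ is nilpotent.
\end{thm}

\begin{proof}
It suffices to show that $z^{\wedge s}=0$ for large $s$ whenever $Z$ is finite and $z\in\pi_nZ$ maps to zero in $MU_nZ$. Since $z$ is torsion, we may localize at $p$. Then $z$ has positive Adams--Novikov filtration. Choose $w\geq1$ such that $Z$ is $(n-w)$-connective, and choose $m\geq2$ with $p^m\geq w+2$. Let $Y$ be as in Lemma~\ref{lem:even}, with cells in dimensions $0$ through $k$, say.

Let $M$ be a $BP_*BP$-comodule of finite type which vanishes in degrees less than $c$. We claim that
\[\Ext^{s,t}_{BP_*BP}(BP_*,M\otimes_{BP_*}BP_*Y)=0\qquad\text{for }t<c+sp^m.\]
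If $IM=0$, this group is $\Ext^{s,t}_{\cP_*}(\bF_p,M\otimes H_*Y)$, and Lemma~\ref{lem:line} applies after dualizing. So the claim holds for each $M/I^jM$. In each bidegree the cobar complex for $M$ is a finitely generated $\bZ_{(p)}$-module, on which the $I$-adic and $p$-adic topologies agree. Passing to the limit over $j$, we see that the $p$-completion of our group vanishes. The group is finitely generated, so the claim follows.

The estimate in Step~2 of the proof of Theorem~\ref{thm:extended} now applies to the Adams--Novikov spectral sequence of $DY\wedge Y\wedge Z^{\wedge s}$. It shows that $Y\wedge z^{\wedge s}$ is null for $s>k$. So the telescope $U=\colim_s\Sigma^{-ns}Z^{\wedge s}$ satisfies $Y\wedge U=0$.

Let $B$ be the localization of $S_{(p)}$ away from the localizing subcategory generated by $Y$. This localization is smashing \cite{Mil92}, so $B$ is an $E_\infty$-ring with $B\wedge Y=0$. Since $H\bZ\wedge Y$ is a nonzero free $H\bZ_{(p)}$-module, we have $H\bZ\wedge B=0$. Corollary~\ref{cor:may}, applied to $1\in\pi_0B$, gives $B=0$. Thus $S_{(p)}$ lies in the localizing subcategory generated by $Y$. It follows that $U=0$, and so $z^{\wedge s}=0$ for large $s$.
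\end{proof}

\subsection{Applications to bordism}

The Thom spectrum of an infinite loop map $G\to\mathit{SO}$ is a connective $E_\infty$-ring $MG$. Under the Thom isomorphism, the Hurewicz image of a closed $G$-manifold is the image of its fundamental class in the homology of $BG$. So we obtain explicit exponents in the setting of \cite[\S4.1]{MNN15}, and they do not depend on $G$.

\begin{prop}\label{prop:bordism}
Let $G\to\mathit{SO}$ be an infinite loop map, and let $M$ be a closed $G$-manifold of dimension $n\geq1$.
\begin{enumerate}
\item If the fundamental class of $M$ maps to zero in $H_n(BG;\bZ)$, then $M^N$ is a $G$-boundary for $N\geq(n+1)^{n+38}$.
\item If $n$ is odd and all mod $2$ characteristic numbers of the $G$-manifold $M$ vanish, then $M^N$ is a $G$-boundary for $N\geq2(4n+2)^{16}$.
\end{enumerate}
\end{prop}

\begin{proof}
The first bound was established for all $n$ in the proof of Theorem~\ref{thm:A}. For the second, apply Theorem~\ref{thm:B} to $[M]^2$, which is killed by $2$.
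\end{proof}

\subsection{Possible refinements of Theorem~\ref{thm:A}}

We have not determined the exact rate of growth. For even $n$, Theorem~\ref{thm:A} places $\log\nu(n)$ between constant multiples of $n$ and $n\log n$. The logarithm enters in Proposition~\ref{prop:induction}, where the whole descent from $p^a$ to $1$ is repeated after each of about $\log_pn$ Tate constructions. The example of Section~\ref{sec:A} involves only height one. We do not know whether several heights can contribute multiplicatively.

One can also ask for the optimal exponent in Theorem~\ref{thm:DHS} for connective rings. This problem is raised in \cite[\S1]{Mat16} and is related to questions of Hopkins \cite{Hop08} about vanishing curves in the Adams--Novikov spectral sequence. We do not settle it. Our examples are detected by complex bordism and give no lower bound for it.

\appendix

\section{Smith complexes}\label{sec:smith}

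We prove Lemmas~\ref{lem:smith} and~\ref{lem:even}. The construction is due to J.~Smith; see \cite[App.~C]{Rav92} and \cite[\S4]{HS98}. Its use with group actions on lens spaces follows \cite{KL20}. We give the details in order to control the dimension.

Fix $q\geq1$ and $q'\geq0$. Put $\mu=q+\lfloor q'/(p-1)\rfloor$, and consider the partition $\lambda$ of $r=(p-1)\mu(\mu+1)/2$ with rows
\[\lambda_i=(p-1)(\mu+1-i)\qquad(1\leq i\leq\mu).\]
For $0\leq h\leq p-2$, the box in row $i$ and column $(p-1)c-h$ has hook length $p(\mu+1-i-c)+h+1$, which is prime to $p$. Hence the Young symmetrizer of $\lambda$, divided by the product of the hook lengths, is an idempotent $\varepsilon\in\bZ_{(p)}[\Sigma_r]$.

For a finite-dimensional graded $\bF_p$-vector space $V$, let $S(V)$ be the summand of $V^{\otimes r}$ cut out by $\varepsilon$, where $\Sigma_r$ acts with Koszul signs. We say that $V$ has dimension $(i|j)$ if its even and odd parts have dimensions $i$ and $j$.

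\begin{lemma}\label{lem:schur}
Suppose that $V$ has dimension $(q|q')$.
\begin{enumerate}
\item $S(V)\neq0$.
\item Let $\Gamma$ be a finite connected cocommutative Hopf algebra acting on $V$. If the top class of $\Gamma$ takes some homogeneous element of $V$ to a nonzero element of even degree, then $S(V)$ is free over $\Gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $U$ have dimension $(i|j)$. Lifting $U$ to a free graded $\bZ_{(p)}$-module shows that $S(U)$ has the same dimension as the corresponding rational Schur functor. By the hook theorem of Berele and Regev \cite{BR87}, this is nonzero if and only if $\lambda_{i+1}\leq j$. Now $\lambda_{q+1}\leq q'<\lambda_q$. This proves (1). It also shows that $S(U)=0$ if $i<q$ and $j\leq q'$.

In (2), the given element generates a free $\Gamma$-submodule, since the top class spans the socle of $\Gamma$. This submodule splits off, because $\Gamma$ is self-injective. It contains a nonzero even class, so a complement $U$ satisfies $S(U)=0$. As a module over $\Gamma$ and $\Sigma_r$, we have $V^{\otimes r}=U^{\otimes r}\oplus N$, where $N$ is the sum of the tensor products having at least one free factor. So $S(V)$ is a summand of the free $\Gamma$-module $N$, and is therefore free.
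\end{proof}

Let $P^s_t\in\cA$ be the Milnor basis element dual to $\xi_t^{p^s}$. If $s<t$, then $(P^s_t)^p=0$. We use the freeness criterion of Adams--Margolis and Moore--Peterson \cite{AM71,MP73}; see also \cite{MW81}. It says that a finite module over a finite sub-Hopf algebra of $\cA$ is free if it is free over each of the subalgebras $\bF_p[P^s_t]/(P^s_t)^p$ with $s<t$, and each of the exterior algebras $E(Q_i)$, which that sub-Hopf algebra contains.

For $s<t$, the algebra $\bF_p[\xi_t]/\xi_t^{p^{s+1}}$, with $\xi_t$ primitive, is a Hopf algebra quotient of the dual Steenrod algebra. Its dual is a sub-Hopf algebra
\[\Gamma_{s,t}=\bF_p[P^0_t,\dots,P^s_t]/\bigl((P^0_t)^p,\dots,(P^s_t)^p\bigr)\subset\cA,\]
which is free over $\bF_p[P^s_t]/(P^s_t)^p$. The top class of $\Gamma_{s,t}$ is dual to $\xi_t^j$, where $j=p^{s+1}-1$.

\begin{proof}[Proof of Lemma~\ref{lem:smith}]
Take $q'=q=p^m$. Let $\rho$ be the complex regular representation of $A$. Let $L$ be the quotient of the unit sphere of $\rho$ by the scalar action of the $p$th roots of unity. This is a lens space of dimension $2q-1$ with a smooth $A$-action. Put $K=L^r$. This is a closed smooth $(A\times\Sigma_r)$-manifold, hence a finite equivariant CW complex. Since $\mu\leq2q$, we have $r\leq3(p-1)q^2<3q^3$. So $k=r(2q-1)<6q^4$.

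The vector space $V=H^*L$ has dimension $(q|q)$, and $H^*X(K)=S(V)$.

Suppose that $p$ is odd. Then $V=E(u)\otimes\bF_p[y]/y^q$ with $|u|=1$ and $y=\beta u$. The algebra $\cA(m-1)$ contains $Q_i$ exactly for $i\leq m-1$, and $P^s_t$ exactly for $s+t\leq m-1$. In the first case $Q_iu=y^{p^i}\neq0$. In the second case, with $s<t$, the top class of $\Gamma_{s,t}$ takes $y^j$ to $y^{jp^t}$, which is nonzero because $jp^t<q$.

Suppose that $p=2$. Then $V=\bF_2[u]/u^{2q}$ and $Q_i=P^0_{i+1}$. The algebra $\cA(m-1)$ contains $P^s_t$ exactly for $s+t\leq m$. For such $s<t$, the top class of $\Gamma_{s,t}$ takes $u^j$ to the even class $u^{j2^t}$, which is nonzero because $j2^t<2q$.

In both cases, Lemma~\ref{lem:schur}(2) and the freeness criterion show that $S(V)$ is free over $\cA(m-1)$.

A point of $L$ is fixed by $A$ if and only if it is represented by a simultaneous eigenvector. Each of the $q$ characters of $A$ occurs once in $\rho$, so $L^A$ is a disjoint union of $q$ circles. Its cohomology again has dimension $(q|q)$. By Lemma~\ref{lem:schur}(1), $X(K^A)$ is nonzero. It is a retract of the $p$-local suspension spectrum of $(L^A)^r_+$, which is a wedge of spheres. So a bottom cell of $X(K^A)$ maps to one of these spheres with degree prime to $p$, and hence splits off.
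\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:even}]
Take $q=p^m$ and $q'=0$, and put $Y=X((\mathbb{CP}^{q-1})^r)$. Then $Y$ has only even cells, and $H^*Y=S(\bF_p[y]/y^q)$ is nonzero by Lemma~\ref{lem:schur}(1). Regard $P^s_t$ and $\Gamma_{s,t}$ as lying in $\cP$, doubling degrees if $p=2$. The algebra $\cP(m-2)$ contains $P^s_t$ exactly for $s+t\leq m-1$. For such $s<t$, the top class of $\Gamma_{s,t}$ takes $y^j$ to $y^{jp^t}\neq0$. We conclude as before.
\end{proof}

\end{document}
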